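\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Mixing time of the open KPZ equation]{The mixing time of the open KPZ equation, uniformly in the length and the boundary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the total variation mixing time of the open KPZ equation on $[0,L]$ up to universal constants, simultaneously for all $L\ge 1/2$ and all real boundary parameters $u,v$. Its order is
$(L^{3/2}+L^2\max(u_-,v_-))/(1+L|u_-^2-v_-^2|)$.
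Along any sequence of parameters with $L+u_-+v_-\to\infty$, cutoff occurs if and only if $L|u_-^2-v_-^2|\to\infty$, and we compute the cutoff time. We also bound the spectral gap and the synchronization rate explicitly. The main tools are two exact identities obtained by Gaussian integration by parts, and an inequality for non-intersecting polymers that follows from Kahane's comparison principle.
\end{abstract}

\maketitle

\section{Introduction}

The open KPZ equation on $[0,L]$ with boundary parameters $u,v\in\R$ is
\[
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,\qquad \partial_xh(t,0)=u,\qquad \partial_xh(t,L)=-v,
\]
where $\xi$ is space-time white noise. By definition $h=\log Z$, where $Z$ is the mild solution of
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad \partial_xZ(t,0)=(u-\tfrac12)Z(t,0),\qquad \partial_xZ(t,L)=-(v-\tfrac12)Z(t,L).
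\end{equation}
The initial condition may be any nonzero finite nonnegative measure $f$. Modulo multiplication by constants, $Z$ is a Markov process, with transition kernel $P_t$.

Parekh \cite{Par22}, using the strong Feller property from \cite{KM22}, proved that this process has a unique invariant measure $\rho=\rho^{u,v}$ and that
\[
d(t):=\sup_f\|P_t(f,\cdot)-\rho\|_{TV}\le Ce^{-ct}.
\]
He also proved that solutions driven by the same noise synchronize exponentially fast. His equation, with Robin parameters $A,B$, is a rescaling of \eqref{she} with $L=\frac12$, $u=\frac12+2A$, $v=\frac12-2B$. The constants come from compactness, and he asked how the mixing time and the spectral gap,
\[
t_{\rm mix}(\epsilon):=\inf\{t:d(t)\le\epsilon\},\qquad {\rm gap}:=-\lim_{t\to\infty}t^{-1}\log d(t),
\]
depend on the length and on the boundary parameters, and whether there is cutoff. (Total variation distances here lie in $[0,1]$.)

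Since then $\rho$ has been identified for all parameters \cite{DGR25,SY26}, completing the program of \cite{CK24,BLD22,BKWW23,BCY24}, and stationary variance bounds have been proved for $u,v\ge0$ \cite{CDZ25}. Mixing times have been studied for exclusion processes. For open TASEP the order is $N^{3/2}$ in the maximal current phase \cite{Sch23,SS22}, and there is cutoff at a time of order $N$ in the high and low density phases \cite{ES22}. For open ASEP see \cite{GNS23,FS25}. We know of no published estimate on the parameter dependence for the equation itself.

We find the order of the mixing time by a single formula, with constants that depend on none of the parameters. Write $x_\pm=\max(\pm x,0)$ and
\[
a=\max(u_-,v_-),\qquad b=\min(u_-,v_-),\qquad m=\max(a,L^{-1/2}),
\]
\[
T=\frac{mL^2}{1+L(a^2-b^2)},\qquad \gamma=\frac1{mL^2}+(a^2-b^2)\min(1,a-b).
\]

\begin{thm}[Mixing time for all parameters]\label{mix}
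There are universal constants $c,C>0$ such that for all $L\ge\frac12$ and $u,v\in\R$,
\[
cT\le t_{\rm mix}(1/4)\le CT.
\]
\end{thm}

Thus the order is $L^{3/2}$ if $a\le L^{-1/2}$, and $\min(aL^2,L/(a-b))$ otherwise. The parameters may depend on $L$ in any way, so the theorem covers every crossover between the phases, as well as arbitrarily strong boundaries. In the setting $L=\frac12$ of \cite{Par22} it says that $1/t_{\rm mix}$ has order $a-b+(1+a)^{-1}$. Hence the constants in Parekh's theorem can be chosen uniformly over a set of boundary parameters exactly when this quantity is bounded below on that set.

The upper bound follows from a stronger statement, because $\gamma T\ge c$. Let $\Delta_t$ be the supremum, over all pairs of solutions $h,h'$ driven by the same noise, of the oscillation of $h(t,\cdot)-h'(t,\cdot)$.

\begin{thm}[Spectral gap and synchronization]\label{gap}
With universal constants, for all $L\ge\frac12$, $u,v\in\R$ and $t\ge CT$,
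\[
d(t)\le e^{-c\gamma t},\qquad \E[\Delta_t\wedge1]\le e^{-c\gamma t}.
\]
Moreover $c\gamma\le{\rm gap}\le\frac12(a^2-b^2)+C/L$. In particular the gap has order $a^2-b^2$ when $a-b\ge1$.
\end{thm}

We expect the gap to have order $\gamma$ for all parameters. We do not prove this: the two bounds match only when $a-b$ stays away from zero, or when $mL$ stays bounded.

A sequence of parameters has \emph{cutoff} if $t_{\rm mix}(\epsilon)/t_{\rm mix}(1-\epsilon)\to1$ for every $\epsilon\in(0,1)$.

\begin{thm}[Criterion for cutoff]\label{cut}
Consider any sequence $(L,u,v)$ with $L\ge\frac12$ and $L+a\to\infty$. It has cutoff if and only if $L(a^2-b^2)\to\infty$. In that case, for every $\epsilon\in(0,1)$,
\[
t_{\rm mix}(\epsilon)=(1+o(1))\frac{4aL}{a^2-b^2}.
\]
\end{thm}

Let us describe the proofs. Solutions have synchronized once the polymer from $0$ to $0$ is likely to meet the polymer from $L$ to $L$. If $L(a^2-b^2)$ is large, one wall attracts both polymers. This is the mechanism used for TASEP in \cite{ES22}. We quantify it by an exponential moment identity of the kind used in last passage percolation by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20}. If $L(a^2-b^2)$ is bounded, we show that two disjoint polymers gain no more from the noise than two polymers in independent environments. They must therefore meet once the free energy fluctuates by more than the cost $mL$ of crossing the interval. The lower bounds come from sharp estimates on the growth rate of the height.

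\medskip\noindent\textbf{Outline:} Section 2 collects facts about \eqref{she}. Section 3 proves the exact identities. Section 4 proves the upper bounds on $d(t)$. Section 5 proves the lower bounds and completes the three theorems.

\section{Properties of the Robin SHE and its invariant measure}

Constants $c,C$ are universal unless stated otherwise. Throughout, $L\ge\frac12$. Any other positive lower bound would do, with different constants, and we use this in Lemma \ref{slope} and in the last proof of the paper. Reflecting the interval exchanges $u$ and $v$, so we may assume $u\le v$. Then $a=u_-$ and $b=v_-$. Put
\[
W=mL,\qquad \mu_\theta=\tfrac12\theta^2-\tfrac1{24},\qquad e_\theta(x)=e^{\theta x},\qquad G_\theta(x)=e^{B(x)+\theta x},
\]
where $B$ is a standard Brownian motion independent of $\xi$. Each of $1$, $\sqrt L$, $|\log L|$ and $m$ is at most $CW$. The norm $\|B\|=\sup_{[0,L]}|B|$ satisfies $|\log\E e^{\lambda\|B\|}|\le C|\lambda|\sqrt L+\lambda^2L$ for $\lambda\in\R$.

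Let $Z_{r,t}(x,y)=Z^{u,v}_{r,t}(x,y)$ be the solution at $(t,y)$ started from $\delta_x$ at time $r$, and let $Z_t=Z_{0,t}$. All boundary parameters share the same noise. We write
\[
Zf(y)=\int f(dx)Z(x,y),\qquad Z^*g(x)=\int Z(x,y)g(y)\,dy,\qquad \ip fg=\int g\,df,\qquad Y_t=\ip{Z_t1}1 .
\]
We use the following standard facts.

\begin{enumerate}
\item The propagators are continuous and positive, satisfy the convolution property, and are independent over disjoint time intervals. The kernel $Z_t$ has the same law as its transpose. The variables $\sup_{x,y}Z_t(x,y)^{\pm1}$ have all moments, locally uniformly in $t>0$. See \cite[Section 2]{Par22}, where the proofs do not depend on the length.

\item $Z_t(x,y)$ is the mass of a measure on paths from $x$ to $y$, whose normalization is the polymer measure. Passing from $(u,v)$ to $(u',v')$ multiplies it by $e^{-(u'-u)\ell_0-(v'-v)\ell_L}$, where $\ell_0,\ell_L$ are the boundary local times. Paths that avoid both walls have the same weight as for the equation on $\R$. So $\log Z^{u,v}_t$ is convex and nonincreasing in $(u,v)$, and
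\begin{equation}\label{duh}
Z_t^{u,v}(x,y)-Z_t^{u',v}(x,y)=\frac{u'-u}2\int_0^tZ^{u,v}_{0,r}(x,0)Z^{u',v}_{r,t}(0,y)\,dr,
\end{equation}
with the analogous formula at $L$.

\item (Karlin--McGregor.) For $x_1<x_2$ and $y_1<y_2$, $\det[Z_t(x_i,y_j)]$ is the mass of the non-intersecting pairs of paths from $x_i$ to $y_i$. In particular it is nonnegative.

\item Let $\vartheta\ge1+a$ and $\eta=\vartheta^{-2}$. The Robin heat kernel $p_t=\E Z_t$ satisfies $p_\eta(0,x)\le C\vartheta^2e^{-\vartheta x}/(1+u_+)$, and similarly at $L$. (Rescale to $\eta=1$, where the Robin coefficients are at least $-1$. The factor $(1+u_+)^{-1}$ appears because the local time of a reflected Brownian motion from $0$, up to a fixed time or up to a hitting time, has a bounded density.)
\end{enumerate}
For spatially mollified noise, (2) and (3) follow from the Feynman--Kac formula. They pass to the limit by $L^2$ convergence of the chaos expansions.

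Define
\[
{\det}_t=Z_t(0,0)Z_t(L,L)-Z_t(0,L)Z_t(L,0),\qquad \tau_t=\frac{\det_t}{Z_t(0,0)Z_t(L,L)} .
\]
By (3), the largest cross ratio of $Z_t$ is attained at the corners. Therefore $\Delta_t$ is the diameter of the image of $Z_t$ in Hilbert's projective metric, and $\tau_t=1-e^{-\Delta_t}$. By Birkhoff's theorem \cite{Bir57}, applied to KPZ in \cite{Ros22}, $\tanh(\Delta_t/4)$ is the Lipschitz constant of $Z_t$ in this metric. It is thus submultiplicative over consecutive time intervals, and $\tau_t$ is nonincreasing.

Integrating the inequality in (3) gives, for positive $f,g$,
\begin{equation}\label{corner}
Z_t(i,i)\ge\frac{Z_tf(i)\,Z_t^*g(i)}{\ip{Z_tf}g},\qquad i\in\{0,L\}.
\end{equation}
For upper bounds at the corners, put $\hat Z_t(i,j)=n_in_jZ_t(i,j)$ with $n_0=1+u_+$ and $n_L=1+v_+$, and put $k_i(x)=e^{-\vartheta|x-i|}$. Apply Jensen's inequality to the noise in the first and last $\eta$ units of time. By (4), for concave increasing $\varphi$ and $t\ge2\eta$,
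\begin{equation}\label{ends}
\E\varphi\big(\hat Z_t(i,j)\big)\le\E\varphi\big(C\vartheta^4\ip{Z_{t-2\eta}k_i}{k_j}\big),\qquad i,j\in\{0,L\}.
\end{equation}

Write $f\preceq g$ if $g/f$ is nondecreasing.

\begin{lem}[Comparison]\label{comp}
Let $u\le u'$.
\begin{enumerate}
\item[(i)] If $v\ge v'$ and $f\preceq g$, then $Z_t^{u,v}f\preceq Z_t^{u',v'}g$. Samples of $\rho^{u,v}$ and $\rho^{u',v'}$ can be coupled in the same order.
\item[(ii)] The ratio $Z_t^{u',v}(L,L)/Z_t^{u,v}(L,L)$ is at least $\tau_t^{u,v}$, and it is nonincreasing in $v$.
\end{enumerate}
\end{lem}

\begin{proof}
By (3), each propagator $Z$ preserves $\preceq$, and $Z(0,\cdot)\preceq Zg\preceq Z(L,\cdot)$ for every $g$. By \eqref{duh}, $Z_t^{u,v}f$ is a positive combination of $Z_t^{u',v}f$ and the functions $Z^{u',v}_{r,t}(0,\cdot)$. All of these are $\preceq Z_t^{u',v}g$. The same argument at $L$ gives $Z_t^{u',v}g\preceq Z_t^{u',v'}g$. Letting $t\to\infty$ gives the coupling.

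In a non-intersecting pair the right path does not touch $0$, which gives the first part of (ii). For the second part, \eqref{duh} at $L$ gives
\[
\partial_v\log Z_t(L,L)=-\frac12\int_0^t\frac{F_r(L)}{\ip{F_r}1}\,dr,\qquad F_r=Z_{0,r}(L,\cdot)Z_{r,t}(\cdot,L).
\]
By (i) the integrand is nondecreasing in $u$.
\end{proof}

We now recall the invariant measure. Let $B_1,B_2$ be independent standard Brownian motions, let $D=B_1-B_2$, and reweight their law by
\begin{equation}\label{two}
\frac1{N_L(u,v)}\,e^{-vD(L)}\Big(\int_0^Le^{-D}\Big)^{-(u+v)},
\end{equation}
where $N_L$ is the normalizing constant. Then $e^{B_1}$ has law $\rho^{u,v}$, for all $L>0$ and $u,v\in\R$ \cite[Theorem 1.1]{DGR25}, \cite{SY26}. We always normalize samples of $\rho$ to equal $1$ at $0$. In particular $G_\theta\sim\rho^{\theta,-\theta}$. Under \eqref{two}, $B_1+B_2$ is still a Brownian motion independent of $D$, and
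\begin{equation}\label{lap}
\E e^{\lambda D(L)}=N_L(u+\lambda,v-\lambda)/N_L(u,v).
\end{equation}
Reversing $D$ shows that $N_L$ is symmetric. For $u,v>0$ one has \cite{BLD22,BKWW23}
\begin{equation}\label{spec}
N_L(u,v)=\frac1{2\pi\Gamma(u+v)}\int_0^\infty\Big|\frac{\Gamma(u+ik)\Gamma(v+ik)}{\Gamma(2ik)}\Big|^2e^{-k^2L}\,dk .
\end{equation}

Finally let $J=J(u,v)=\E\log Z_1g(0)$, where $g\sim\rho$ is independent of the noise. Since $Z_t^*g/Z_t^*g(0)\sim\rho$, for every initial condition $f$,
\begin{equation}\label{mean}
\E\log\ip{Z_tf}g=Jt+\E\log\ip fg .
\end{equation}
By (1) it follows that $J=\lim t^{-1}\E\log Z_t(x,y)$ for all $x,y$. In particular $J$ is nonincreasing in $u$ and $v$.

\section{Two exact identities and their consequences}

Suppose that $dX=(\alpha X+\beta)\,dx+X\sum_ic_i\,dB_i$ on $[0,L]$, with $\alpha,\beta$ adapted and $c_i$ constant. Gaussian integration by parts gives
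\begin{equation}\label{ibp}
\E\big[F\,(X(L)-X(0))\big]=\E\int_0^L\Big(F(\alpha X+\beta)+X\sum_ic_i\mathcal D^i_xF\Big)dx,
\end{equation}
where $\mathcal D^i$ is the Malliavin derivative in $B_i$. Below, $F$ is a product of powers of exponential functionals of Brownian motion, so all terms are integrable.

Our first identity is a continuum analogue of the one in \cite{EJS20}. A closely related It\^o computation is one of the steps of \cite{DGR25}, and integration by parts is used for KPZ in a similar spirit in \cite{GQ24}.

\begin{prop}[Exponential moments]\label{ejs}
Let $u,v\in\R$, $s=u+v$ and $\kappa(u,v)=\frac16(u^3+v^3)-\frac s{24}$. For every initial condition $f$,
\[
\E\ip{Z_tf}{G_{-v}}^s=e^{\kappa(u,v)t}\,\E\ip f{G_{-v}}^s .
\]
\end{prop}

\begin{proof}
\textit{Step 1.} Let $z=e^h$ be a deterministic $C^2$ function satisfying the boundary conditions in \eqref{she}. Put $G=G_{-v}$, $I(x)=\int_0^xzG$, $I=I(L)$, $\pi=zG/I$, $\Pi=I(\cdot)/I$ and $w=\frac12-v$. Let $\sE$ be the expectation tilted by $I^s$. Apply \eqref{ibp} with $(X,F)$ equal to $(zG,I^{s-1})$, $(zGI(\cdot),I^{s-2})$ and $(h'zG,I^{s-1})$. Since $\mathcal D_x\log I=1-\Pi(x)$, $\int\pi\Pi=\frac12$ and $\int\pi\Pi(1-\Pi)=\frac16$, we get
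\begin{align*}
\sE\textstyle\int\pi h'&=\sE[\pi(L)-\pi(0)]-w-\tfrac{s-1}2,\\
\sE\textstyle\int\pi\Pi h'&=\sE\big[\pi(L)-\textstyle\int\pi^2\big]-\tfrac w2-\tfrac{s-2}6,\\
\sE\textstyle\int\pi(h''+h'^2)&=\sE[w\pi(L)-(u-\tfrac12)\pi(0)]-(w+s-1)\,\sE\textstyle\int\pi h'+(s-1)\,\sE\int\pi\Pi h'.
\end{align*}
Substitute the first two lines into the third. The boundary terms cancel because $w+s-1=u-\frac12$, leaving
$\sE\int(\pi z''/z+(s-1)\pi^2)=v^2-vs+\frac{s^2}3-\frac1{12}$.
Multiplying by $\frac s2\E I^s$ gives
\begin{equation}\label{gen}
\E\big[\tfrac s2I^{s-1}\ip{z''}G+\tfrac{s(s-1)}2I^{s-2}\ip{z^2}{G^2}\big]=\kappa\,\E I^s .
\end{equation}

\textit{Step 2.} Let $\Psi(f)=\E\ip fG^s$ and $z_t=Z_tf$. For fixed $G$, the semimartingale $\ip{p_\epsilon z_t}G$ has drift $\frac12\ip{(p_\epsilon z_t)''}G$ and quadratic variation rate $\ip{z_t^2}{(p_\epsilon G)^2}$. Apply It\^o's formula to its $s$th power, average over $G$, and use \eqref{gen} with $z=p_\epsilon z_t$. The drift of $\Psi(p_\epsilon z_t)$ equals $\kappa\Psi(p_\epsilon z_t)$ plus the average over $G$ of
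\[
\tfrac{s(s-1)}2\ip{p_\epsilon z_t}G^{s-2}\big(\ip{z_t^2}{(p_\epsilon G)^2}-\ip{(p_\epsilon z_t)^2}{G^2}\big).
\]
By (1) and dominated convergence this error tends to zero in $L^1$ as $\epsilon\to0$, boundedly on compact subsets of $t>0$. So $e^{-\kappa t}\Psi(z_t)$ is a martingale for $t>0$. This means that the proposition holds almost surely with $z_r$ in place of $f$, for each $r>0$. By (1), both sides are weakly continuous in $f$, and we let $r\to0$.
\end{proof}

Since $|\log(G_{-v}/e_{-v})|\le\|B\|$ and $B$ is independent of the noise, Proposition \ref{ejs} gives
\begin{equation}\label{mom}
\frac1s\log\E\ip{Z_t^{u,v}f}{e_{-v}}^s=\frac{\kappa(u,v)}s\,t+\log\ip f{e_{-v}}+O\big(\sqrt L+|s|L\big),\qquad s=u+v\ne0 .
\end{equation}
We will use it with $\kappa(-\theta,\theta+s)/s=\kappa(\theta+s,-\theta)/s=\mu_\theta+\theta s/2+s^2/6$.

The next formula was derived by Barraquand \cite{Bar24}, assuming convergence of the log-gamma polymer on a strip. We give a direct proof.

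\begin{prop}[Growth rate]\label{rate}
For all $u,v\in\R$, $\;J(u,v)=-\frac1{24}+\frac12\partial_L\log N_L(u,v)$.
\end{prop}

\begin{proof}
Let $s=-(u+v)$, $I_1(x)=\int_0^xe^{B_1}$, $I_2(x)=\int_0^xe^{-D}$ and $I_j=I_j(L)$. By Girsanov's theorem, \eqref{two} is the law of Brownian motions with drifts $-v$ and $v$, tilted by $I_2^s$, and with these drifts $N_L=e^{v^2L}\E I_2^s$. Let $\sE$ be the tilted expectation. Put $\pi=e^{B_1}/I_1$ and $\omega=e^{-D}/I_2$, with distribution functions $\Pi$ and $\Omega$. It\^o's formula for $\log\ip{Z_te^{B_1}}1$ gives
\[
-2J=\sE\big[(u-\tfrac12)\pi(0)+(v-\tfrac12)\pi(L)+\textstyle\int\pi^2\big].
\]
Set $\alpha_1=\sE\int\pi\Omega$, $\alpha_2=\sE\int\pi\Pi\Omega$ and $\alpha_3=\sE\int\pi(\omega+(s-1)\Omega^2)$. Then \eqref{ibp} gives
\begin{align*}
\sE[\pi(L)-\pi(0)]&=u+s\alpha_1&&(X=e^{B_1},\ F=I_2^sI_1^{-1}),\\
\sE\pi(L)&=\tfrac u2-\tfrac1{12}+s\alpha_2+\sE\textstyle\int\pi^2&&(X=e^{B_1}I_1(\cdot),\ F=I_2^sI_1^{-2}),\\
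\sE\pi(L)&=(u+\tfrac12)\alpha_1+\alpha_2+\alpha_3&&(X=e^{B_1}I_2(\cdot),\ F=I_2^{s-1}I_1^{-1}),\\
\sE\omega(L)&=v-u+2u\alpha_1+2\alpha_2+\alpha_3&&(X=e^{-D}I_1(\cdot),\ F=I_2^{s-1}I_1^{-1}).
\end{align*}
The last line uses $\int\omega\Pi=1-\int\pi\Omega$, $\int\omega\Pi^2=1-2\int\pi\Pi\Omega$ and $2\int\omega\Pi\Omega=1-\int\pi\Omega^2$. Subtracting the third line from the fourth gives $\alpha_2=\sE[\omega(L)-\pi(L)]+u-v+(\frac12-u)\alpha_1$. Now eliminate $\sE\pi(0)$ and $\sE\int\pi^2$ with the first two lines. The terms in $\alpha_1$ and $\pi(L)$ cancel, and $-2J=\frac1{12}-v^2-s\,\sE\omega(L)$. Finally $v^2+s\,\sE\omega(L)=\partial_L\log N_L$.
\end{proof}

\begin{cor}\label{J}
For all $u,v\in\R$ we have $|J(u,v)-\mu_a|\le C/L$.
\end{cor}

\begin{proof}
\textit{Lower bound.} Let $u,v>0$. By Euler's product,
\begin{equation}\label{euler}
|\Gamma(x+ik)|^2=\Gamma(x)^2\prod_{j\ge0}\big(1+k^2/(x+j)^2\big)^{-1}
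\end{equation}
decreases in $k$. So the mean of $k^2$ under the weight in \eqref{spec} is at most its mean under $k\sinh(2\pi k)e^{-k^2L}$, which is at most $C/L$. Thus $J\ge\mu_0-C/L$, and by monotonicity this holds for $u,v\ge0$. If $u=-a<0$ and $v\le0$, then $J\ge J(-a,a)=\mu_a$. If $u=-a<0<v$, Lemma \ref{comp}(ii) gives $J(-a,v)\ge J(-a,0)+J(0,v)-J(0,0)\ge\mu_a-C/L$.

\textit{Upper bound.} We have $J\le J(-a,-a)=\mu_a+M'(L)/(2M(L))$, where $s=2a$, $M(\ell)=\E I_\ell^s$, $I_\ell=\int_0^\ell e^S$ and $S(x)=\sqrt2B(x)-sx$. We may assume $s>0$. Tilting by $e^{sS(\ell)}$ and reversing the path gives
\[
M'(\ell)=s\,\E\big[I_\ell^{s-1}e^{S(\ell)}\big]=s\,\E I_\ell^{s-1}.
\]
If $s\le1$, then $M$ is concave and $M'(L)/M(L)\le1/L$. Let $s>1$. Dufresne's identity \cite{Duf01} says that $1/I_\ell$ has the law of $\zeta_\ell=(\int_0^\ell e^{\sqrt2B(x)+sx}dx)^{-1}$ plus an independent Gamma$(s)$ variable. Hence
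\[
\Gamma(s)\,\E I_\ell^{s-1}=\E\int_0^\infty e^{-y}(1+\zeta_\ell/y)^{1-s}\,dy .
\]
For $\ell\ge\frac14$ this lies in $[c,1]$, because $e^{sx}\ge sx$ gives $\PP(s\zeta_\ell\le C)\ge\frac12$. So $M(L)\ge\int_{L/2}^LM'\ge cLM'(L)$.
\end{proof}

The next lemma shows that a strongly repulsive wall costs only the factor $1+u_+$ that we built into $\hat Z$. The reflected statement holds at $L$.

\begin{lem}[Profile bound]\label{prof}
Let $u,v\in\R$, and let $F=Z_t1$ or $F\sim\rho$. For $\lambda\ge0$,
\[
\E\big(\sup F/F(0)\big)^\lambda\le(1+u_+)^\lambda e^{C\lambda W+C\lambda^2L}.
\]
\end{lem}

\begin{proof}
Let $p=u_++m$ and $(u',v')=(p+m,-m)$. By Lemma \ref{comp} we can couple $e^H\sim\rho^{u',v'}$ with $G_m\preceq e^H$. This order implies $\sup H\le H(L)+2\|B\|$. A sample of $\rho^{u,v}$ can also be coupled below $e^H$. Moreover $Z_t^{u,v}G_m$ and $Z_t^{m,-m}G_m$ are both $\preceq Z_t^{u',v'}e^H$, and the last two profiles are stationary. Finally $|\log(Z_t1/Z_tG_m)|\le W+\|B\|$. By H\"older's inequality it therefore suffices to prove the stated bound for $\E e^{\lambda H(L)}$.

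Let $\Xi(w)=\log N_L(p-w,w)$, which is convex by \eqref{lap}. Since $p>0$, the functional $(\int e^{-D})^{-p}$ is log-concave. Girsanov's theorem and Pr\'ekopa's theorem then show that $\Xi(w)-w^2L$ is concave. So $0\le\Xi''\le2L$, and
\[
\log\E e^{\lambda H(L)}=\tfrac14\lambda^2L+\Xi(-m-\tfrac\lambda2)-\Xi(-m)\le-\tfrac\lambda2\Xi'(-m)+\tfrac12\lambda^2L .
\]
Take $w=\frac12\min(1,L^{-1/2})$ and $x=p-w\ge w$. From \eqref{euler} and $\Gamma(x+\frac w2)\le x^{w/2}\Gamma(x)$,
\[
\Big|\frac{\Gamma(x+\frac w2+ik)}{\Gamma(x+ik)}\Big|^2\le x^w\Big(1+\frac{k^2}{x^2}\Big),\qquad\Big|\frac{\Gamma(\frac w2+ik)}{\Gamma(w+ik)}\Big|^2\le C .
\]
The mean of $k^2$ in \eqref{spec} is at most $C/L\le Cx^2$, so $\Xi(\frac w2)-\Xi(w)\le w\log p+C$. By convexity $-\Xi'(w)\le2\log p+C\sqrt L$. Since $\Xi''\le 2L$, we conclude that $-\Xi'(-m)\le2\log(1+u_+)+CW$.
\end{proof}

\begin{lem}[Mean slope]\label{slope}
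For each $\epsilon>0$ there is $K$ such that the following holds. If $\theta>b\ge0$, $L(\theta^2-b^2)\ge K$ and $g\sim\rho^{-\theta,-b}$, then $\E\log g(L)\le-(1-\epsilon)\theta L$.
\end{lem}

\begin{proof}
We may assume $\epsilon<1$. The function $\phi_\ell(x)=\log N_\ell(-x,x-\theta-b)$ is convex and symmetric about $\frac{\theta+b}2$, so it is nondecreasing on $[\frac{\theta+b}2,\theta]$. By \eqref{lap}, $\phi_L'(\theta)=-2\E\log g(L)$. Put $\epsilon'=\epsilon/3$. For $x$ in this range and $\ell\ge\epsilon'L$, Proposition \ref{rate} and Corollary \ref{J} give $|\partial_\ell\phi_\ell(x)-x^2|\le C_\epsilon/\ell$. Integrate over $\ell\in[\epsilon'L,L]$. With $\zeta=\epsilon'(\theta-b)$ we get
\[
\zeta\phi_L'(\theta)\ge\phi_L(\theta)-\phi_L(\theta-\zeta)\ge(2\theta\zeta-\zeta^2)(1-\epsilon')L-C'_\epsilon .
\]
Divide by $\zeta$, and use $\zeta\le\epsilon'\theta$ and $1/(\theta-b)\le2\theta L/K$.
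\end{proof}

\section{Meeting of polymers and the upper bounds}

We first pass from synchronization to total variation, by a coupling through change of measure. This replaces the use of the strong Feller property in \cite{Par22}.

\begin{lem}\label{tv}
For $t,r>0$ we have $d(t+r)\le\PP(\Delta_t>1)+\sqrt{L/r}\;\E[\Delta_t\wedge1]\le2(1+\sqrt{L/r})\,\E\tau_t$.
\end{lem}

\begin{proof}
Suppose $f\le g\le e^\Delta f$ with $\Delta\le1$. For $0\le t\le r$ put $z_t=(1-\frac tr)Z_tg+\frac trZ_tf$. Then $z$ starts from $g$, ends at $Z_rf$, and solves \eqref{she} with noise $\xi+V$, where $V=(Z_tf-Z_tg)/(rz_t)$. The process $V$ is adapted and $|V|\le(e^\Delta-1)/r$. Girsanov's theorem and Pinsker's inequality give
\[
\|P_r(f,\cdot)-P_r(g,\cdot)\|_{TV}\le\tfrac12(e^\Delta-1)\sqrt{L/r}\le\Delta\sqrt{L/r}.
\]
Apply this to any two solutions at time $t$, on the event $\Delta_t\le1$. The second inequality holds because $\Delta_t\wedge1\le2\tau_t$.
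\end{proof}

\begin{prop}[One wall attracts both polymers]\label{drift}
If $0<s\le\min(1,a-b)$ and $t\ge2(1+a)^{-2}$, then
\[
\log\E\tau_t\le\frac s3\Big[2aL-\tfrac12(a+b)(a-b-s)t+C\big(\sqrt L+\log(1+a)+sL\big)\Big].
\]
\end{prop}

\begin{proof}
Here $u=-a$ and $v\ge-b$. Write $Z'=Z_t^{b+s,-b}$ and $Z''=Z_t^{-a,a-s}$. Lemma \ref{comp}(ii) and monotonicity give
\[
\tau_t\le\frac{Z'(L,L)}{Z_t^{-a,-b}(L,L)}\le\frac{Z'(L,L)}{Z''(L,L)} .
\]
Take $f=G_{-a}$ and $g=e_{s-a}\le1$ in \eqref{corner}. We have $Z''f\succeq Z_t^{-a,a}f$, and the latter is a multiple of $e^{\tilde B(x)-ax}$ for a Brownian motion $\tilde B$. Hence
\[
\tau_t\le Z'(L,L)\cdot\ip{Z''\delta_L}{e_{s-a}}^{-1}\cdot Le^{aL+2\|\tilde B\|}.
\]
We bound $s^{-1}\log\E(\cdot)^s$ for each factor, up to the error term in the statement. For the first we get $(\mu_b+\frac{bs}2+\frac{s^2}6)t$, by \eqref{ends} with $\vartheta=1+a$, the bound $k_L\le e^{-bL}e_b$, and \eqref{mom}. For the second we get $aL-(\mu_a-\frac{as}2+\frac{s^2}6)t$, by \eqref{mom} with exponent $-s$. For the third we get $aL$. Now use $\tau_t\le\tau_t^{s/3}$ and H\"older's inequality.
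\end{proof}

When neither wall dominates, the polymers meet because of fluctuations.

\begin{prop}[Meeting without drift]\label{meet}
\begin{enumerate}
\item[(i)] For all $n,K>0$ there are $W_0,q_0>0$ such that $\PP(\tau_{nWL}<\frac12)\ge q_0$ whenever $L(a^2-b^2)\le K$ and $W\ge W_0$.
\item[(ii)] For every $W_0$ there are $t,q_0>0$ such that $\PP(\tau_t<\frac12)\ge q_0$ whenever $W\le W_0$.
\end{enumerate}
\end{prop}

The proof needs two lemmas. The first rests on \eqref{bk} below, which plays the role of the van den Berg--Kesten inequality. Inequalities of that type for polymers on the line were proved in \cite{GHZ25}.

\begin{lem}\label{step}
Let $0<s\le1$, $u'\ge u$, $v'\ge v$, $\eta=(1+a)^{-2}$ and $t\ge2\eta$. Then
\[
\E\big[Y_t^{3s/2};\,\tau_t\ge\tfrac12\big]\le e^{C(sW+s^2L)}\Big(\E\big(Y^{u,v'}_{t-2\eta}\big)^s\;\E\big(Y^{u',v}_{t-2\eta}\big)^s\Big)^{3/4}.
\]
\end{lem}

\begin{proof}
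\textit{Step 1.} We claim that
\begin{equation}\label{bk}
\E\,{\det}_t^s\le\E Z_t^{u,v'}(0,0)^s\;\E Z_t^{u',v}(L,L)^s .
\end{equation}
Mollify the noise so that its spatial covariance is the Neumann heat kernel $R_\epsilon\ge0$ at time $\epsilon$. Let $V(\chi)$ be its integral along a path $\chi$. This Gaussian field has covariance $Q(\chi,\chi')=\int_0^tR_\epsilon(\chi_r,\chi'_r)\,dr\ge0$. Write $\mathcal W(X)=e^{X-\E X^2/2}$. Let $\nu_0,\nu_L$ be the reflected bridge measures from $0$ to $0$ and from $L$ to $L$, including their Robin weights, and let $\mathcal N$ be the set of non-intersecting pairs. The mollified determinant is
\[
\iint_{\mathcal N}e^{Q(\chi_1,\chi_2)}\,\mathcal W\big(V(\chi_1)+V(\chi_2)\big)\,\nu_0(d\chi_1)\,\nu_L(d\chi_2).
\]
Deleting the factor $e^Q$ changes it by $\iint_{\mathcal N}(e^Q-1)\,d\nu_0\,d\nu_L$ in $L^1$. This tends to zero with $\epsilon$. Indeed $Q\to0$ on $\mathcal N$, since disjoint continuous paths stay a positive distance apart, and the exponential moments of $Q$ are bounded uniformly in $\epsilon$.

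Kahane's inequality \cite{Kah85} says that for a centered Gaussian field $X$ and $0<s\le1$, the moment $\E(\int\mathcal W(X)\,d\nu)^s$ does not increase when the covariance of $X$ increases pointwise. Let $V'$ be an independent copy of $V$. Since $Q\ge0$, the covariance of $V(\chi_1)+V(\chi_2)$ dominates that of $V(\chi_1)+V'(\chi_2)$. So for an upper bound we may use the second field. On $\mathcal N$ the path $\chi_1$ avoids $L$ and $\chi_2$ avoids $0$, so we may also replace $v$ by $v'$ in $\nu_0$, and $u$ by $u'$ in $\nu_L$. Dropping the restriction to $\mathcal N$ and letting $\epsilon\to0$ gives \eqref{bk}.

\textit{Step 2.} Use \eqref{corner} with $f=g=1$ at both walls, and the bound $Y_t\le L\sup F$ for $F=Z_t1$ and $F=Z_t^*1$. This gives
\[
Y_t^2\le\mathcal E\,\hat Z_t(0,0)\hat Z_t(L,L),\qquad\mathcal E=\prod_{F\in\{Z_t1,Z_t^*1\}}\ \prod_{i\in\{0,L\}}\frac{L\sup F}{n_iF(i)} .
\]
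On $\{\tau_t\ge\frac12\}$ we therefore have $Y_t^2\le2\mathcal E\,n_0^2n_L^2\det_t$. By H\"older's inequality, the left side of the lemma is at most $(\E(2\mathcal E)^{3s})^{1/4}(\E(n_0^2n_L^2\det_t)^s)^{3/4}$. Bound the first factor by Lemma \ref{prof}, and the second by \eqref{bk} and \eqref{ends}.
\end{proof}

\begin{lem}[Lower bounds on moments]\label{low}
\begin{enumerate}
\item[(i)] For $s>0$,
\[
s^{-1}\log\E\big(Y_t^{-a,a+2s}\big)^s\ge\big(\mu_a+\tfrac{as}2-CsL^{-1/2}\big)t-C(W+sL).
\]
\item[(ii)] If $CL^{-1/2}\le s\le c$ and $t\ge Cs^{-3}$, then $s^{-1}\log\E(Y_t^{u,v})^s\ge(\mu_0+cs^2)t$ for all $u,v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $f,g$ be independent copies of $G_{-a-s}$, and let $U(w)=\ip{Z_t^{-a,w}f}g$. Let $\sE$ be the expectation tilted by $U(a+s)^s$. By log-convexity in $w$, \eqref{duh} and Jensen's inequality,
\[
\E U(a+2s)^s\ge\E U(a+s)^s\cdot\exp\Big(-\frac{s^2}2\int_0^t\sE\frac{f_r(L)g_r(L)}{\ip{f_r}{g_r}}\,dr\Big),
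\]
where $f_r=Z_{0,r}f$ and $g_r=Z^*_{r,t}g$ have parameters $(-a,a+s)$. Apply Proposition \ref{ejs} to the initial condition $F+\epsilon\delta_L$ and differentiate at $\epsilon=0$. For every positive continuous $F$ this gives
\[
\E\big[\ip F{g_r}^{s-1}g_r(L)\big]=e^{\kappa(t-r)}\E\big[\ip Fg^{s-1}g(L)\big],
\]
and similarly for $f_r$. As $f_r$ and $g_r$ are independent, the integrand equals $\E[\ip fg^{s-1}f(L)g(L)]/\E\ip fg^s$. Tilting by $(f(L)g(L))^s$ and reversing the paths turns this into $\E\hat I^{s-1}/\E\hat I^s$, where $\hat I=\int_0^Le^{\sqrt2B(x)+2ax}dx$. Since $\hat I^s$ and $\hat I^{-1}$ are negatively correlated, the ratio is at most $\E\hat I^{-1}\le\E I_L^{-1}$, where $I_\ell=\int_0^\ell e^{\sqrt2B}$. By reversal, $\partial_\ell\E\log I_\ell=\E I_\ell^{-1}$, which decreases in $\ell$. So
\[
\E I_L^{-1}\le\tfrac2L\,\E\log(I_L/I_{L/2})\le CL^{-1/2}.
\]
To finish, note that $\E U(a+s)^s=e^{\kappa t}\E\ip fg^s\ge e^{\kappa t}(Le^{-(a+s)L})^s$ by Jensen's inequality, and that $U(a+2s)\le Y_t^{-a,a+2s}\sup f\,\sup g$ with independent factors.

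(ii) We use two results for the equation on $\R$. First, $r^{-1/3}(\log Z_r(0,0)+r/24)$ converges in law as $r\to\infty$ to a multiple of the Tracy--Widom distribution, which is unbounded above \cite{ACQ11}. Second, for the polymer $\chi$ from $0$ to $0$ in time $r\ge1$, the annealed laws of $r^{-2/3}\sup|\chi|$ are tight \cite{DZ24}. So there are $p\in(0,\frac12)$ and $M$ such that for large $r$, with probability at least $p$, the paths with $\sup|\chi|\le Mr^{2/3}$ have mass at least $2e^{r^{1/3}-r/24}$.

Let $\mathcal I$ be the unit interval centered at $L/2$. By shear invariance and (2), if $r$ is large and $Mr^{2/3}+1<L/2$, then
\[
\E Z^{u,v}_r(x,y)^s\ge p\,e^{s(r^{1/3}-r/24)},\qquad x,y\in\mathcal I.
\]
Let $r_0=(2s^{-1}\log(1/p))^3$, and choose $r\in[r_0,2r_0]$ such that $j=t/r$ is an integer. Our hypotheses make this possible and ensure both conditions on $r$. The right side above is then at least $e^{sr(\mu_0+cs^2)}$. Restrict the paths in $Y_t$ to lie in $\mathcal I$ at all multiples of $r$. Jensen's inequality on $\mathcal I^{j+1}$ and independence give
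\[
\E Y_t^s\ge\int_{\mathcal I^{j+1}}\prod_{i=1}^j\E Z_r(x_{i-1},x_i)^s\,dx\ge e^{st(\mu_0+cs^2)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{meet}]
Steps 1--3 prove (i), and Step 4 proves (ii).

\textit{Step 1.} Let $t_*=nWL$ and $q=\PP(\tau_{t_*}<\frac12)$. Take $s_0\ge1/W$ and an integer $k\ge1$. Put $s_j=(3/2)^js_0$ and $t_j=t_*-2(k-j)\eta$ for $0\le j\le k$, where $\eta=(1+a)^{-2}$. With the choices made below, $s_k\le1$ and $t_0\ge0$ once $W_0$ is large. Let $\theta=a+2s_k$ and
\[
\bar Y_t=\max\big(Y_t^{u,v\vee\theta},\,Y_t^{u\vee\theta,v}\big)\le Y_t,\qquad\psi_t(s)=s^{-1}\log\E\bar Y_t^s-\mu_at .
\]
For $s\le2s_k$, both terms in the maximum are stochastically dominated by $Y_t^{-a,a+s}$, the second after a reflection. So \eqref{mom} gives
\begin{equation}\label{apriori}
\psi_t(s)\le\big(\tfrac{as}2+\tfrac{s^2}6\big)t+C(W+sL),\qquad s_0\le s\le2s_k .
\end{equation}
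Write $\psi_j=\psi_{t_j}(s_j)$ and $M=\max_j\exp(s_j\psi_{t_j}(2s_j))$. Apply Lemma \ref{step} on $\{\tau_{t_{j+1}}\ge\frac12\}$. Apply Cauchy--Schwarz on the complement, which has probability at most $q$. This gives
\[
e^{s_{j+1}\psi_{j+1}}\le e^{s_{j+1}(\psi_j+C(W+s_jL))}+q^{1/2}M .
\]
Suppose that $q\le M^{-2}$. Then $(\psi_{j+1})_+\le(\psi_j)_++C(W+s_jL)$. Summing over $j$ and bounding $\psi_0$ by \eqref{apriori} yields
\begin{equation}\label{flat}
\psi_{t_*}(s_k)\le\big(\tfrac{as_0}2+\tfrac{s_0^2}6\big)t_*+C(kW+s_kL).
\end{equation}
We will choose $s_0$ and $k$ so that \eqref{flat} is false and $M$ is bounded in terms of $n$ and $K$. This will prove (i).

\textit{Step 2.} Let $\Lambda=a^2L$, and suppose $\Lambda\ge K_1$, where $K_1>\max(K,1)$ is chosen below. Then $W=aL$. Also $b>0$, so $v<0$ and $\bar Y_t\ge Y_t^{-a,\theta}$. Take $k=1$ and $s_0=\sigma/W$ with $\sigma\ge1$. Then
\[
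as_0t_*=n\sigma W,\qquad s_0^2t_*=\frac{n\sigma^2W}\Lambda,\qquad s_0L^{-1/2}t_*=\frac{n\sigma W}{\sqrt\Lambda},\qquad s_0L=\frac{\sigma W}\Lambda .
\]
So \eqref{flat} and Lemma \ref{low}(i) give
\[
\frac{n\sigma}4\le C\Big(1+\frac{\sigma+n\sigma^2}\Lambda+\frac{n\sigma}{\sqrt\Lambda}\Big).
\]
This is false if we choose first $\sigma=\sigma(n)$ and then $K_1$ large. By \eqref{apriori}, $M$ is bounded in terms of $n$.

\textit{Step 3.} Suppose $a^2L\le K_1$. Then $W^2\le K_1L$, so $L$ is large when $W_0$ is. Take $s_0=L^{-1/2}$, so that $s_k=\sigma L^{-1/2}$ with $\sigma=(3/2)^k$. Since $t_*\ge nL^{3/2}$, Lemma \ref{low}(ii) applies at $s_k$ if $k$ and then $W_0$ are large. Together with \eqref{flat} and $t_*/L=nW$, it gives
\[
n(c\sigma^2-K_1)\le nK_1+C(k+\sigma).
\]
This is false for large $k=k(n,K_1)$. By \eqref{apriori}, $M$ is bounded in terms of $n$ and $K_1$.

\textit{Step 4.} Let $W\le W_0$, so that $L\le W_0^2$ and $a\le2W_0$. In this step constants depend on $W_0$. The function $y_t=\E Y_t=\ip1{p_t1}$ is log-convex in $t$ and is at least its Dirichlet counterpart. So $y_{t-2\eta}/y_t\le y_0/y_{2\eta}\le C$. Lemma \ref{step} with $s=1$, $u'=u$, $v'=v$ then gives $\E[Y_t^{3/2};\tau_t\ge\frac12]\le Cy_t^{3/2}$ for $t\ge2$.

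On the other hand, the spatial average of the noise contributes to $Y_t$ an independent factor $e^{\beta_t/\sqrt L-t/(2L)}$, where $\beta$ is a standard Brownian motion. Hence $\E Y_t^{3/2}\ge e^{3t/(8L)}y_t^{3/2}$. For a large fixed $t$ we obtain $\E[Y_t^{3/2};\tau_t<\frac12]\ge y_t^{3/2}\ge c$. Since $\E Y_t^3\le\E(Y_t^{-2W_0,-2W_0})^3\le C$, Cauchy--Schwarz proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}, except for the upper bound on the gap]
From the definitions one checks that
\begin{equation}\label{elem}
\gamma T\ge c(1+a-b),\qquad L/T\le C(1+a-b).
\end{equation}
Suppose $L(a^2-b^2)\ge1$. Then $T$ has order $W/(a^2-b^2)$, and $\gamma$ has order $(a^2-b^2)\min(1,a-b)$. Take $s=\frac12\min(1,a-b)$ in Proposition \ref{drift}. The bracket is at most $CW-\frac14(a^2-b^2)t$, so $\E\tau_t\le e^{-c\gamma t}$ for $t\ge CT$.

Suppose $L(a^2-b^2)\le1$. Then $T$ and $1/\gamma$ both have order $WL$. Proposition \ref{meet} with $n=K=1$ gives $\PP(\tau_{CT}<\frac12)\ge c$, and so $\E\tanh(\Delta_{CT}/4)\le1-c$. Submultiplicativity, independence and the inequality $\tau_t\le4\tanh(\Delta_t/4)$ again give $\E\tau_t\le e^{-c\gamma t}$ for $t\ge CT$.

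In both cases apply $\Delta_t\wedge1\le2\tau_t$ and Lemma \ref{tv} with $r=t$. By \eqref{elem}, the prefactors are absorbed by changing $c$ and $C$.
\end{proof}

\section{Corner estimates and proofs of the main theorems}

Let $X_t(i,j)=\log\hat Z_t(i,j)$. In the next two lemmas we fix $\theta\ge a$, put $\vartheta=1+\theta$ and $\eta=\vartheta^{-2}$, and assume $t\ge2\eta$. Errors are measured by
\[
\mathcal R=\sqrt L+\log\vartheta+\sqrt{\theta t}+t/L .
\]
We will use the following observation: if $s>0$, $y\ge0$ and $\E e^{sX}\le e^{sy}$, then $\E X_+\le y+1/s$.

\begin{lem}\label{diag}
We have $\E(\mu_at-X_t(0,0))_+\le C\mathcal R$ and $\E(\mu_bt-X_t(L,L))_+\le C\mathcal R$.
\end{lem}

\begin{proof}
We treat the left wall without assuming $u\le v$, which covers both claims. Let $\alpha=u_-$, $X=X_t(0,0)$ and $s=\min(1,(\alpha t+L)^{-1/2})$. Increasing $v$ decreases $X$, so we may assume $v\ge\alpha+s$.

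Apply \eqref{corner} with independent $f,g\sim\rho$. By \eqref{mean}, $\E\log Z_t(0,0)\ge Jt-\E\log\ip fg$. Moreover $\E\log\ip fg\le2\log(1+u_+)+C\sqrt L$. For $u\le0$ this follows by comparison with $\rho^{0,0}$. For $u>0$ it follows from Lemma \ref{prof}, in which now $W=\sqrt L$. So Corollary \ref{J} gives $\E(\mu_\alpha t-X)\le C\mathcal R$.

Next use \eqref{ends}, the bounds $Z^{u,v}\le Z^{-\alpha,\alpha+s}$ and $k_0\le e_{-\alpha-s}$, and \eqref{mom}. They give
\[
s^{-1}\log\E e^{sX}\le\big(\mu_\alpha+\tfrac{\alpha s}2+\tfrac{s^2}6\big)t+C\big(\sqrt L+\log\vartheta+sL\big)\le\mu_\alpha t+C\mathcal R .
\]
As $1/s\le C\mathcal R$, we get $\E(X-\mu_\alpha t)_+\le C\mathcal R$. Adding the two estimates proves the lemma.
\end{proof}

\begin{lem}\label{off}
For each $\epsilon>0$ there is $K\ge1$ such that if $L(\theta^2-b^2)\ge K$, then
\[
\E\big(X_t(L,0)-\mu_\theta t+\theta L\big)_+\le\epsilon\theta L+C\mathcal R .
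\]
The same bound holds for $X_t(0,L)$, which has the same law.
\end{lem}

\begin{proof}
Let $t'=t-2\eta$, $y=\mu_\theta t'-\theta L$ and $Z'=Z_{t'}^{-\theta,-b}\ge Z_{t'}^{u,v}$. By \eqref{ends} with $\varphi(x)=\log(1+xe^{-y})$, it suffices to bound $\E(\log\ip{Z'k_L}{k_0}-y)_+$. Independently of the noise, couple $g\sim\rho^{-\theta,-b}$ with $G_{-\theta}\preceq g$. Let
\[
V=\log\ip{Z'k_L}g+\|B\| .
\]
Since $e^{\|B\|}g\ge e_{-\theta}\ge k_0$, it suffices to bound $\E(V-y)_+$.

The order $G_{-\theta}\preceq g$ also gives $\ip{k_L}g\le g(L)e^{2\|B\|}$. So \eqref{mean}, Corollary \ref{J} and Lemma \ref{slope} give $\E(V-y)\le\epsilon\theta L+C\mathcal R$. Now let $s=(\theta t+L)^{-1/2}$, which is at most $\theta$. Then
\[
V\ge\log\ip{Z_{t'}^{-\theta,\theta-s}k_L}{e_{s-\theta}}-sL,\qquad\ip{k_L}{e_{s-\theta}}\ge ce^{-\theta L}/\vartheta .
\]
By \eqref{mom} with exponent $-s$, $\E e^{s(y-V)}\le e^{Cs\mathcal R}$. Hence $\E(y-V)_+\le C\mathcal R$. Add this to the bound on $\E(V-y)$.
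\end{proof}

We distinguish initial conditions by the observable $\Theta(f)=\log\frac{n_Lf(L)}{n_0f(0)}$. It satisfies
\[
\Theta(Z_t\delta_0)=X_t(0,L)-X_t(0,0),\qquad\Theta(Z_t\delta_L)=X_t(L,L)-X_t(L,0).
\]
Let $K=L(\theta^2-b^2)$, and suppose that $t(\theta^2-b^2)/(\theta L)\in[1,8]$. Then $t\ge L/\theta\ge2\eta$. Moreover
\[
\sqrt L+\sqrt{\theta t}\le\frac{C\theta L}{\sqrt K},\qquad\frac tL\le\frac{8\theta L}K,\qquad\log\vartheta\le\log(1+2\theta L),\qquad\theta L\ge\sqrt{K/2}.
\]
So $\mathcal R/(\theta L)\to0$ as $K\to\infty$. The two lemmas and Markov's inequality now give
\begin{equation}\label{obs}
\begin{aligned}
\Theta(Z_t\delta_0)&\le-\theta L+\tfrac12(\theta^2-a^2)t+o(\theta L),\\
\Theta(Z_t\delta_L)&\ge\theta L-\tfrac12(\theta^2-b^2)t-o(\theta L).
\end{aligned}
\end{equation}
The errors are $o(\theta L)$ in probability as $K\to\infty$, uniformly in all other parameters.

\begin{proof}[Proof of Theorem \ref{mix}]
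The upper bound follows from the bound on $d(t)$ in Theorem \ref{gap} and from \eqref{elem}. For the lower bound, let $K_0\ge1$ be a large universal constant, and choose
\[
\theta^2=\max(a^2,\,b^2+K_0/L),\qquad t=\frac{\theta L}{\theta^2-b^2}.
\]
Then $\frac12(\theta^2-a^2)t\le\frac12(\theta^2-b^2)t=\frac12\theta L$. By \eqref{obs}, the event $\{\Theta>0\}$ has probability at least $0.9$ under $P_t(\delta_L,\cdot)$ and at most $0.1$ under $P_t(\delta_0,\cdot)$. So $d(t)\ge0.4$. Finally $\theta\ge m$, which gives $t\ge T/K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
The hypothesis says that $W\to\infty$.

\textit{Step 1.} Suppose $L(a^2-b^2)\to\infty$. Put $t_c=4aL/(a^2-b^2)$ and fix $\epsilon\in(0,\frac12)$. Eventually $W=aL$, and $\sqrt L+\log(1+a)=o(W)$. Apply Proposition \ref{drift} with $t=(1+\epsilon)t_c$ and $s=\epsilon'\min(1,a-b)$. If $\epsilon'$ is small in terms of $\epsilon$, the bracket is eventually at most $-\epsilon W$, so $\E\tau_t\le e^{-\epsilon sW/3}$. We have $sW\to\infty$, and $L/t_c\le a-b\le1+2sW/\epsilon'$. Lemma \ref{tv} with $r=\epsilon t_c$ therefore gives $d((1+2\epsilon)t_c)\to0$.

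Now use \eqref{obs} with $\theta=a$. At time $2t_c$ it gives $\Theta(Z_{2t_c}\delta_0)\le-W+o(W)$. Since $d(2t_c)\to0$, the same bound holds in probability under $\rho$. At time $t=(1-\epsilon)t_c$ it gives $\Theta(Z_t\delta_L)\ge-W+2\epsilon W-o(W)$. Hence $d((1-\epsilon)t_c)\to1$, and there is cutoff at $t_c$.

\textit{Step 2.} Otherwise $L(a^2-b^2)\le K$ along a subsequence. By Theorem \ref{mix} we can fix $n=n(K)$ with $4nWL\le t_{\rm mix}(\frac14)$. Proposition \ref{meet}(i), in which we may take $q_0\le\frac12$, and Lemma \ref{tv} give $d(2nWL)\le1-q_0+(nW)^{-1/2}$ for large $W$. So eventually $t_{\rm mix}(1-\frac{q_0}2)\le\frac12t_{\rm mix}(\frac{q_0}2)$, and there is no cutoff.
\end{proof}

\begin{proof}[Proof of the upper bound on the gap in Theorem \ref{gap}]
Fix $L,u,v$ and let $t\to\infty$. By (3), $\det_t$ is at least the mass of the paths from $0$ to $0$ in $[0,L/2)$, times the mass of the paths from $L$ to $L$ in $(L/2,L]$. Each mass is a decreasing limit of propagators on an interval of length $L/2$, as the parameter at the midpoint tends to $+\infty$. Lemma \ref{diag} is uniform in that parameter, so
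\[
\E\log{\det}_t\ge(\mu_a+\mu_b-C/L)t-o(t).
\]
Also $\E\log Z_t(i,i)=Jt+o(t)$. Corollary \ref{J} and Jensen's inequality give
\[
\E\Delta_t\ge\E\tau_t\ge\exp\big(-(\tfrac12(a^2-b^2)+C/L)t-o(t)\big).
\]
On the other hand, $\Delta_t=\Theta(Z_t\delta_L)-\Theta(Z_t\delta_0)$. For $t\ge1$ and every $f$, $|\Theta(Z_tf)|\le\max_{i\in\{0,L\}}|\Theta(Z_{t-1,t}\delta_i)|$. The law of the right side does not depend on $t$, and it has all exponential moments by (1). Truncating $\Theta$ at $\pm t$ gives $\E\Delta_t\le4t\,d(t)+O(e^{-\lambda t})$ for every $\lambda$. Comparing the two bounds on $\E\Delta_t$ completes the proof.
\end{proof}

\begin{thebibliography}{BKWW23}
\bibitem[ACQ11]{ACQ11} G. Amir, I. Corwin, J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem[Bar24]{Bar24} G. Barraquand. Integral formulas for two-layer Schur and Whittaker processes. arXiv:2409.08927.
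\bibitem[BCY24]{BCY24} G. Barraquand, I. Corwin, Z. Yang. Stationary measures for integrable polymers on a strip. arXiv:2306.05983.
\bibitem[BLD22]{BLD22} G. Barraquand, P. Le Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. arXiv:2105.15178.
\bibitem[Bir57]{Bir57} G. Birkhoff. Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.} 85 (1957).
\bibitem[BKWW23]{BKWW23} W. Bryc, A. Kuznetsov, Y. Wang, J. Weso{\l}owski. Markov processes related to the stationary measure for the open KPZ equation. arXiv:2105.03946.
\bibitem[CDZ25]{CDZ25} A. Contreras Hip, S. Das, A. Zitridis. Fluctuation exponents of the open KPZ equation in the maximal current phase. arXiv:2508.11094.
\bibitem[CK24]{CK24} I. Corwin, A. Knizel. Stationary measure for the open KPZ equation. arXiv:2103.12253.
\bibitem[DZ24]{DZ24} S. Das, W. Zhu. Short- and long-time path tightness of the continuum directed random polymer. arXiv:2205.05670.
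\bibitem[Duf01]{Duf01} D. Dufresne. An affine property of the reciprocal Asian option process. \emph{Osaka J. Math.} 38 (2001).
\bibitem[DGR25]{DGR25} A. Dunlap, Y. Gu, T. Rosati. Invariant measures for the open KPZ equation: an analytic perspective. arXiv:2512.03328.
\bibitem[ES22]{ES22} D. Elboim, D. Schmid. Mixing times and cutoff for the TASEP in the high and low density phase. arXiv:2208.08306.
\bibitem[EJS20]{EJS20} E. Emrah, C. Janjigian, T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. Preprint, 2020.
\bibitem[FS25]{FS25} P. Ferrari, D. Schmid. Mixing times for the open ASEP at the triple point. arXiv:2501.03951.
\bibitem[GHZ25]{GHZ25} S. Ganguly, M. Hegde, L. Zhang. van den Berg--Kesten-type correlation inequalities for disjoint polymers in the KPZ universality class. arXiv:2512.17823.
\bibitem[GNS23]{GNS23} N. Gantert, E. Nestoridi, D. Schmid. Mixing times for the simple exclusion process with open boundaries. arXiv:2003.03781.
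\bibitem[GQ24]{GQ24} Y. Gu, J. Quastel. Integration by parts and invariant measure for KPZ. Preprint, 2024.
\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem[KM22]{KM22} A. Knizel, K. Matetski. The strong Feller property of the open KPZ equation. Preprint, 2022.
\bibitem[Par22]{Par22} S. Parekh. Ergodicity results for the open KPZ equation. Preprint, 2022.
\bibitem[Ros22]{Ros22} T. Rosati. Synchronization for KPZ. \emph{Stoch. Dyn.} 22 (2022).
\bibitem[Sch23]{Sch23} D. Schmid. Mixing times for the TASEP in the maximal current phase. \emph{Ann. Probab.} 51 (2023).
\bibitem[SS22]{SS22} D. Schmid, A. Sly. Mixing times for the TASEP on the circle. Preprint, 2022.
\bibitem[SY26]{SY26} D. Schmid, Z. Yang. Stationary measures of the open KPZ equation: a short proof. arXiv:2610.37618.
\end{thebibliography}

\end{document}
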